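\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}

\title{Learning Smoothed Polytopes with Polynomially Many Facets\\ from Gaussian Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning an intersection of $k$ halfspaces in $\R^d$ under the Gaussian distribution is a basic problem for which the known algorithms take quasi-polynomial time when $k$ is a power of $d$. We show that the problem is solvable in polynomial time, for $k$ any polynomial in $d$, once the normal vectors of an arbitrary instance have been perturbed by random vectors of any fixed length. The same holds for all instances with incoherent normals. Both results follow from a theorem under a deterministic condition. The algorithm needs only positive examples, reaches any inverse-polynomial error, returns at most $k$ halfspaces, and recovers the parameters of every facet that is not negligible. It works with derivatives of the logarithm of the Gaussian mass of the translated polytope. These do not involve the unknown normalizing constant, and a single facet changes them additively. We extract that change from a cumulant tensor of bounded order and follow it until the facet can be found by linear programming.
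\end{abstract}

\section{Introduction}

Intersections of halfspaces, or \emph{polytopes}, are among the simplest nonlinear classifiers. They are also the simplest neural networks with one hidden layer and a nonlinear output. Such a set has the form
\begin{equation}\label{eq:K}
K=\{x\in\R^d:\ a_i\cdot x\le\theta_i,\ i=1,\dots,k\},
\end{equation}
with unit normals $a_i$ and real offsets $\theta_i$; it need not be bounded. In the learning problem, points are drawn from the standard Gaussian measure $\gamma$ and labeled by membership in $K$. The task is to find a set $\hat K$ with $\gamma(\hat K\triangle K)\le\varepsilon$. In a harder variant, which is a problem of estimation from truncated data, only the points that fall in $K$ are observed.

For general input distributions the problem is hard under cryptographic assumptions \citep{KS09}; see \citet{APS26} and \citet{PV26} for recent upper bounds. For spherically symmetric inputs it is tractable when $k$ is fixed \citep{BK97,DKS18}. For growing $k$, \citet{KOS08} obtain the running time $d^{O(\log k/\varepsilon^2)}$, and \citet{V10} reduces the superpolynomial factor to $k^{O(\log k/\varepsilon^4)}$. Later work treats truncated samples \citep{KTZ19}, agnostic learning \citep{PSW26} and proper learning \citep{TV26}. \citet{DIKM26} reach $d^{O(\log(k/\varepsilon))}$ in a model with positive and unlabeled examples. All of these bounds are superpolynomial when $k$ is a power of $d$. In the agnostic setting this is unavoidable for statistical query algorithms \citep{HSSV22}.

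Polynomial time is known for polytopes with special structure. Parallelepipeds \citep{FJK96} and simplices \citep{AGR13} can be learned from uniform samples by reduction to independent component analysis. \citet{AGR13} ask whether their moment methods extend to other polytopes, and to labeled Gaussian samples. We are not aware of a polynomial-time algorithm for $k>d$, even when the normals are independent and uniformly random.

Smoothed analysis has removed similar barriers elsewhere. Decision trees and DNF formulas become learnable when a product distribution is perturbed by a constant amount \citep{KST09}. Under Gaussian inputs, ReLU networks with smoothed weights are learnable when they have one hidden layer and a linear output \citep{ATV21}. With two hidden layers and a nonlinear output they are hard to learn, assuming local pseudorandom generators \citep{DSV23}. Polytopes lie between these two cases. The smoothed model of \citet{CKKMS24} is different, as it perturbs the inputs and concerns concepts of low intrinsic dimension.

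We settle the smoothed problem for perturbations of constant length. Let an adversary choose $k\le d^{B}$ unit vectors, add to each an independent Gaussian vector of length about $\varrho$, and let the adversary then choose the offsets. For all fixed $B$ and $\varrho$, we learn the resulting polytope to error $d^{-B}$ in polynomial time. The analysis uses one deterministic property: each facet has a direction that crosses it and is nearly parallel to all the other facets. Pairs of normals may still be strongly correlated, and a point may violate many constraints at once.

The method is built on logarithmic derivatives, which eliminate the normalizing constant, as they do in score matching \citep{H05}. We evaluate them under exponential reweightings of the data, a device used for independent component analysis by \citet{GVX14}. Our tensor step adapts the random contractions of \citet{MSS16} and the spectral truncation of \citet{SS17}. The cumulant tensor of a polytope is, however, not close to a sum of $k$ rank-one terms in general, and we do not decompose it. We show instead that, after a few contractions with the direction attached to a facet, everything except the contribution of that facet is negligible.

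Two limitations should be stated at the outset. The worst-case problem is not resolved here. Also, the exponent of the running time grows as $\varrho$ decreases, so the result does not cover perturbations of vanishing length.

Section~\ref{sec:background} collects the identities on which the method rests, and Section~\ref{sec:method} describes the algorithm. The guarantees are stated in Section~\ref{sec:theory} and proved in Section~\ref{sec:proofs}. Open questions are discussed in Section~\ref{sec:discussion}. Appendix~\ref{app:impl} covers sampling and estimation, and Appendix~\ref{app:conc} contains the probabilistic tools.

\subsection*{Notation}
\begin{enumerate}
\item We write $|x|$ for the Euclidean norm of a vector, $\|T\|$ for the Frobenius norm of a tensor, and $\|M\|_\op$ for the operator norm of a matrix. Contractions are written $T(u,\cdot,\cdot)$, and $\nabla^s$ is the tensor of derivatives of order $s$.
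\item For a convex set $Q$ of positive measure, $\gamma_{Q,\mu}$ is $N(\mu,I)$ conditioned on $Q$, and $\gamma_Q=\gamma_{Q,0}$. The standard Gaussian density is $\phi$.
\item The size of an instance is measured by one parameter $N$, and $\ell=\log N$. We assume $d\ge2$.
\end{enumerate}

\section{Truncated Gaussians and Their Scores}\label{sec:background}

\subsection{Tilted laws}

For a convex set $Q$ of positive measure, define
\[
F_Q(\mu)=\gamma(Q-\mu)=\int_Q\phi(x-\mu)\,dx .
\]
The law $\gamma_{Q,\mu}$ has density proportional to $e^{\mu\cdot x}$ with respect to $\gamma_Q$. If its mean is $\bar x$ and its covariance is $\Sigma$, then
\begin{equation}\label{eq:cum}
\nabla\log F_Q(\mu)=\bar x-\mu,\qquad \nabla^2\log F_Q(\mu)=\Sigma-I,
\end{equation}
and for $t\ge3$ its cumulant tensor of order $t$ is $\nabla^t\log F_Q(\mu)$. For $Q=K$, these derivatives can be estimated by reweighting positive examples, without knowledge of $\gamma(K)$.

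\subsection{The contribution of one facet}

Let $K_j$ be the polytope obtained from \eqref{eq:K} by deleting constraint $j$. Put
\[
E_j=K_j\cap\{a_j\cdot x\ge\theta_j\},\qquad p_j(\mu)=\frac{F_{E_j}(\mu)}{F_{K_j}(\mu)} .
\]
Thus $p_j(\mu)$ is the probability, under $N(\mu,I)$, that constraint $j$ fails given that all others hold. We have
\begin{equation}\label{eq:split}
\log F_K=\log F_{K_j}+\log(1-p_j).
\end{equation}
Let $\pi_j$ be the density of $a_j\cdot x$ under $\gamma_{K_j}$. The density of $a_j\cdot x$ under $\gamma_K$, at its right endpoint $\theta_j$, is
\[
\lambda_j=\frac{\partial}{\partial\theta_j}\log\gamma(K)=\frac{\pi_j(\theta_j)}{1-p_j(0)} .
\]

\begin{example}\label{ex:smooth}
In the \emph{$\varrho$-smoothed model}, $0<\varrho\le1$, the vectors $\bar a_1,\dots,\bar a_k$ are arbitrary with $|\bar a_i|\le1$. The normals are
\[
a_i=\frac{\bar a_i+\xi_i}{|\bar a_i+\xi_i|},\qquad \xi_i\sim N(0,\varrho^2I/d)\ \text{independently}.
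\]
The offsets are arbitrary and may depend on the $\xi_i$. Taking $\bar a_i=0$ gives uniformly random normals.
\end{example}

\begin{example}\label{ex:inc}
The normals are \emph{$\kappa$-incoherent} if $|a_i\cdot a_j|\le d^{-\kappa}$ for $i\ne j$. For $\kappa<1/2$, such systems exist with $k$ any power of $d$. If all offsets are close to $\sqrt{2\log k}$, each facet cuts off mass about $1/k$ or less, while the facets together cut off constant mass.
\end{example}

\section{Cumulant Ascent}\label{sec:method}

\subsection{Methodology}

A facet with small $p_j(0)$ has little effect on the data. Our plan is to move $\mu$ until $p_j(\mu)$ is a constant, and to locate the facet there. The moves use the constants $r,c_1,A,\eta$, which are fixed in Section~\ref{sec:proofs}. Set $t=3(r+1)$ and $R=7/\eta$. One \emph{trial} consists of the following steps.

\begin{enumerate}
\item Set $\mu=0$. Draw the number of rounds uniformly from $\{0,\dots,\lceil\eta^{-2}\log(5\ell)\rceil\}$.
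\item In each round, draw $\hat L$ uniformly from $\{1,\dots,\lceil5\ell\rceil\}$; this is a guess for $\log(1/p_j(\mu))$. Compute a symmetric estimate $\hat T$ of $\nabla^t\log F_K(\mu)$ with error at most $N^{-6}$. Apply the procedure of Section~\ref{sec:extract} to
\[
S=-\hat T,\qquad \tau=c_1e^{-\hat L}\hat L^{t/2},
\]
and obtain a unit vector $v$. Replace $\mu$ by $\mu+\eta\hat L^{1/2}v$. Abandon the trial if $|\mu|>R\sqrt\ell$.
\item Apply the procedure of Section~\ref{sec:locate} at the final $\mu$. It returns a candidate halfspace.
\end{enumerate}

Every step uses fresh samples. We run polynomially many independent trials and screen the candidates as in Section~\ref{sec:screen}.

\subsection{Extracting a direction}\label{sec:extract}

View $S$ as a symmetric tensor of order three on $\R^m$, $m=d^{r+1}$, and let $S_{(1)}$ be its $m\times m^2$ flattening. Let $P$ be the orthogonal projection onto the span of the left singular vectors of $S_{(1)}$ whose singular values are at most $8A^2\tau$. Draw $W\sim N(0,I_m)$ and form the matrix
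\[
B=S(PW,P\,\cdot,P\,\cdot).
\]
Choose at random one of the $n_1=\lceil29A^2\rceil$ eigenvectors of $B$ with the largest absolute eigenvalues, and reshape it as a $d^r\times d$ matrix. Return one of the top $n_2=\lceil44An_1\rceil$ right singular vectors of that matrix, chosen at random and given a random sign. If fewer vectors are available in either choice, choose among all of them.

\subsection{Locating a facet}\label{sec:locate}

This step uses two more constants, $\eta_1$ and $C_1$. Compute estimates $\hat x$ and $\hat\Sigma$ of the mean and covariance of $\gamma_{K,\mu}$. Let $V$ be the span of the eigenvectors of $\hat\Sigma$ with eigenvalue at most $1-\eta_1$. Draw $\hat y$ uniformly from the ball of radius $C_1$ in $V$. With polynomially many samples $x^{(1)},\dots,x^{(n)}$ from $\gamma_{K,\mu}$, solve the linear program
\begin{equation}\label{eq:lp}
\text{maximize } w\cdot\hat\Sigma^{1/2}\hat y\quad\text{subject to}\quad w\cdot(x^{(i)}-\hat x)\le1,\quad i=1,\dots,n .
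\end{equation}
Return the halfspace $\{w\cdot(x-\hat x)\le1\}$, written as $\{\hat a\cdot x\le\hat\theta\}$ with $|\hat a|=1$. Abandon the trial if any of these objects is undefined.

\subsection{Screening the candidates}\label{sec:screen}

Let $\zeta=N^{-15}$. Let $\hat\nu$ be the empirical law of enough new positive examples that it is within $\zeta^2$ of $\gamma_K$ on every halfspace. Keep a candidate if
\begin{equation}\label{eq:test}
\hat\nu(\hat a\cdot x>\hat\theta)\le2\zeta^2\qquad\text{and}\qquad\hat\nu(\hat a\cdot x>\hat\theta-\zeta)\ge\zeta N^{-6}.
\end{equation}
Among the kept candidates, choose a maximal family whose normals are at pairwise distance at least $\sigma/2$, where $\sigma$ is the constant in Assumption~\ref{ass} below. The output $\hat K$ is the intersection of this family.

\section{Theory}\label{sec:theory}

\subsection{Setup and notation}

The algorithm receives independent samples from $\gamma_K$, constants $\sigma,\beta\in(0,1]$, and a number
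\begin{equation}\label{eq:N}
N\ge\max\{d,\ k,\ 1/\gamma(K)\}.
\end{equation}
Running times count arithmetic operations and random draws. Spectral decompositions and linear programs are treated as polynomial-time primitives.

\subsection{Private directions}

\begin{assumption}\label{ass}
For every $j$ there is a unit vector $g_j$ such that
\[
a_j\cdot g_j\ge\sigma,\qquad |a_i\cdot g_j|\le N^{-\beta}\quad\text{for all } i\ne j .
\]
\end{assumption}

The vectors $g_j$ are not known to the algorithm. The assumption places no condition on the offsets. It holds in Example~\ref{ex:inc} with $g_j=a_j$. In Example~\ref{ex:smooth} it holds with $g_j=\xi_j/|\xi_j|$, whatever the $\bar a_i$ are. In that example two normals may have inner product $1-O(\varrho^2)$.

\subsection{Main Results}

\begin{theorem}\label{thm}
For all $\sigma,\beta\in(0,1]$ there are constants $C$ and $N_0$ with the following property. Suppose that $N\ge N_0$ and that \eqref{eq:N} and Assumption~\ref{ass} hold. Then the algorithm of Section~\ref{sec:method} uses at most $N^C$ positive examples and operations, and with probability at least $1-1/N$ the following statements hold.
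\begin{enumerate}
\item[(a)] There is a set $J\subseteq\{1,\dots,k\}$, containing every $j$ with $p_j(0)\ge N^{-5}$, such that $\hat K=\bigcap_{j\in J}\{\hat a_j\cdot x\le\hat\theta_j\}$ and
\[
|\hat a_j-a_j|\le N^{-5},\qquad|\hat\theta_j-\theta_j|\le N^{-5}\qquad(j\in J).
\]
\item[(b)] The output satisfies $\gamma(\hat K\triangle K)\le\gamma(K)/N$.
\end{enumerate}
\end{theorem}

The first corollary is the smoothed result announced in the introduction.

\begin{corollary}\label{cor:smooth}
Fix $\varrho\in(0,1]$ and $B\ge1$. Let $d$ be sufficiently large, let $k\le d^B$ and $\varepsilon\ge d^{-B}$, and let $K$ follow the $\varrho$-smoothed model. There is an algorithm with running time $d^{C(\varrho,B)}$ that, given labeled Gaussian examples, returns a set $\hat K$ with $\gamma(\hat K\triangle K)\le\varepsilon$ with probability at least $1-1/d$. The probability is over the perturbation, the examples and the algorithm. The set $\hat K$ is empty or an intersection of at most $k$ halfspaces. If $\gamma(K)\ge d^{-B}$, positive examples suffice.
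\end{corollary}

The second involves no randomness in the instance.

\begin{corollary}\label{cor:inc}
Fix $\kappa\in(0,1)$ and $B\ge1$. The conclusions of Corollary~\ref{cor:smooth} hold, with running time $d^{C(\kappa,B)}$, for every polytope with $k\le d^B$ facets and $\kappa$-incoherent normals.
\end{corollary}

\section{Proofs}\label{sec:proofs}

Assumption~\ref{ass} and the bounds $d,k\le N$ are in force throughout. The constants $c,C>0$ may depend on $\sigma$, $\beta$ and the fixed parameters named in each lemma. We take $N$ larger than a constant with the same dependence, and $o(1)$ refers to $N\to\infty$. The facts (F1)--(F5) and Lemmas~\ref{lem:appell} and~\ref{lem:extract} are in Appendix~\ref{app:conc}.

\subsection{Flatness along private directions}

Call a polytope \emph{admissible} if its normals are distinct members of $a_1,\dots,a_k$, each taken with either sign. The sets $K$, $K_j$, $E_j$ and their translates are admissible. The signs play no role in this subsection, so we write an admissible polytope as $\{x:\mathsf Ax\le\vartheta\}$, where $\mathsf A$ has rows $a_i$. Let $G(\vartheta)$ be its Gaussian measure.

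The first lemma is related to the derivative bounds of \citet{AHT98} and \citet{FK21} for rectangles under a nondegenerate Gaussian law. Here the law of $\mathsf AZ$ is degenerate when $k>d$. The count of faces uses the normal cone argument of \citet{N03}.

\begin{lemma}\label{lem:offset}
Fix $n\ge1$. The function $G$ is $n$ times continuously differentiable, and $|\partial_h^nG(\vartheta)|\le C\ell^n$ for all $\vartheta$ and all directions $h$ with $\|h\|_\infty\le1$.
\end{lemma}

\begin{proof}
Let $|I|\le n+1$ and $x\in\R^I$. Testing against $g_j$, where $|x_j|$ is largest, gives $|\sum_{i\in I}x_ia_i|\ge(\sigma-nN^{-\beta})\|x\|_\infty$. Hence the eigenvalues of the Gram matrix $\Gamma_I=\mathsf A_I\mathsf A_I^T$ lie in $[c,C]$.

Let $Z\sim\gamma$, and let $Z^\perp$ be its projection on the kernel of $\mathsf A_I$. Let $\phi_I$ be the density of $N(0,\Gamma_I)$. For $l\notin I$ put $b_l=\Gamma_I^{-1}\mathsf A_Ia_l$, so that $|b_l|\le C$. Define
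\[
G_I(\vartheta)=\phi_I(\vartheta_I)\,\Pr\big(a_l\cdot Z^\perp\le\vartheta_l-b_l\cdot\vartheta_I\ \text{for all } l\notin I\big).
\]
The second factor is the probability that the constraints outside $I$ hold, given $\mathsf A_IZ=\vartheta_I$. Since any $n+1$ normals are linearly independent, $G_I$ is continuous for $|I|\le n$. Also, $\partial G_I/\partial\vartheta_l=G_{I\cup\{l\}}$ for $|I|<n$ and $l\notin I$. By the chain rule, for $|I|<n$,
\[
\partial_hG_I=-(h_I^T\Gamma_I^{-1}\vartheta_I)\,G_I+\sum_{l\notin I}(h_l-b_l\cdot h_I)\,G_{I\cup\{l\}} .
\]
Starting from $G_\emptyset=G$, induction gives
\begin{equation}\label{eq:faces}
\partial_h^nG=\sum_{|I|\le n}P_I(\vartheta_I)\,G_I ,
\end{equation}
where $P_I$ is a polynomial of degree at most $n-|I|$ with coefficients bounded by $C$.

The terms with $\|\vartheta_I\|_\infty>\ell$ contribute at most $CN^ne^{-c\ell^2}\le1$ in total, because of the factor $\phi_I$. For each remaining $I$, consider the event that $Z=y+\mathsf A_I^Ts$, where $s\in(0,1/\ell)^I$ and $y$ is a point of the polytope at which exactly the constraints in $I$ are tight. On this event $y$ is the point of the polytope nearest to $Z$, so the events for different $I$ are disjoint. Moreover, $\mathsf A_IZ=\vartheta_I+\Gamma_Is$, and the condition on $y$ involves only $Z^\perp$. The probability of the event is therefore
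\[
G_I\,\det\Gamma_I\int_{(0,1/\ell)^I}e^{-\vartheta_I\cdot s-s^T\Gamma_Is/2}\,ds\ \ge\ c\,\ell^{-|I|}G_I .
\]
So the remaining sets of size $q$ satisfy $\sum G_I\le C\ell^q$. For these sets $|P_I|\le C\ell^{n-q}$, and \eqref{eq:faces} gives the claim.
\end{proof}

Lemma~\ref{lem:offset} bounds derivatives in absolute terms, whereas the polytopes we meet may have mass $N^{-b}$ with $b$ large. Log-concavity converts the absolute bound into a relative one.

\begin{lemma}\label{lem:flat}
Fix $b>0$, $m\ge1$ and $s\ge0$. Suppose that $G(\vartheta)\ge N^{-b}$ and $\|h\|_\infty\le N^{-\beta}$, and put $f(u,\mu)=G(\vartheta-uh-\mathsf A\mu)$. Then
\[
\big\|\partial_u^m\nabla_\mu^s\log f(0,0)\big\|\le C\ell^{s/2}N^{-m\beta/2}.
\]
\end{lemma}

\begin{proof}
Splitting a Gaussian vector into two independent halves gives
\[
f(u,\mu)=\E\,G\big(\sqrt2\,(\vartheta-uh-\mathsf A(\mu+Z/\sqrt2))\big).
\]
By Lemma~\ref{lem:offset}, $\partial_u^nf(u,\cdot)$ is the convolution of $N(0,I/2)$ with a function bounded by $C(\ell N^{-\beta})^n$. Bessel's inequality for the Hermite polynomials then gives
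\[
\|\partial_u^n\nabla^sf\|\le C(\ell N^{-\beta})^n\quad\text{everywhere}.
\]
Let $U=N^{\beta/2}$ and $f_0=f(0,0)$, and fix $n>\max\{m,4b/\beta\}$. On $[-U,U]$, the function $u\mapsto\nabla^sf(u,0)$ is within $N^{-b}\le f_0$ of its Taylor polynomial of degree $n-1$.

First take $s=0$. By (F2), $f(\cdot,0)$ is log-concave, so it is at most $f_0$ on one of the intervals $[-U,0]$ and $[0,U]$. Its Taylor polynomial is bounded by $2f_0$ on that interval. All norms on polynomials of degree below $n$ are equivalent, so after rescaling we see that the polynomial is bounded by $Cf_0$ on $[-U,U]$. Hence $f(u,0)\le Cf_0$ on $[-U,U]$.

Now apply Lemma~\ref{lem:appell} with $Q=\R^d$. Writing $f=f(u,0)$ and using $f_0\ge N^{-b}$, we get for $|u|\le U$
\[
\|\nabla^sf(u,0)\|\le Cf\,(\log(e/f))^{s/2}\le Cf_0\ell^{s/2}.
\]
The Taylor polynomial of $\nabla^sf(\cdot,0)$ obeys a bound of the same form. Test it against unit tensors and use the equivalence of norms again. This yields
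\[
\|\partial_u^{m'}\nabla^{s'}f(0,0)\|\le Cf_0\,\ell^{s'/2}U^{-m'}\qquad(0\le m'\le m,\ 0\le s'\le s).
\]
The derivative of $\log f$ in the statement is a bounded sum of tensor products of factors $\partial_u^{m'}\nabla^{s'}f/f$, whose orders add up to $m$ and $s$. The claim follows.
\end{proof}

\subsection{Score identities for one facet}

From now on we fix $j$ and write $a=a_j$, $\theta=\theta_j$, $g=g_j$ and $\alpha=a\cdot g\ge\sigma$.

\begin{lemma}\label{lem:score}
Fix $b>0$ and suppose that $\gamma(K_j)\ge N^{-b}$. Let $p=p_j(0)$.
\begin{enumerate}
\item[(a)] If $p\ge N^{-5}$, then $g\cdot\nabla\log p_j(0)=\alpha\,\pi_j(\theta)/p+O(N^{-\beta/2})$.
\item[(b)] Suppose that $\gamma(K)\ge N^{-b}$ and $\lambda_j>0$. Let $\bar x$ and $\Sigma$ be the mean and covariance of $\gamma_K$, and let $x^*$ be the barycenter of facet $j$ with respect to the weight $\phi$. Then
\[
\big|(I-\Sigma)g-\alpha\lambda_j(x^*-\bar x)\big|\le C\ell^{1/2}N^{-\beta/2}.
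\]
\item[(c)] If $p<1$, then $\lambda_j\ge cp$. If $p<N^{-5}$, then $\lambda_j\le N^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Moving $\mu$ along $g$ changes the offset of constraint $j$ at rate $\alpha$. It changes each other offset at a rate of at most $N^{-\beta}$, and Lemma~\ref{lem:flat} controls the joint effect of those changes.

For (a), note that $\gamma(E_j)\ge N^{-b-5}$. Therefore
\[
\partial_g\log F_{E_j}(0)=\alpha\,\pi_j(\theta)/p+O(N^{-\beta/2}),\qquad\partial_g\log F_{K_j}(0)=O(N^{-\beta/2}).
\]
Subtracting the two gives (a).

For (b), let $\lambda_j(\mu)$ be the integral of $\phi(x-\mu)$ over facet $j$, divided by $F_K(\mu)$. Then $\partial_g\log F_K(\mu)=-\alpha\lambda_j(\mu)+\partial_u\log f(0,\mu)$, where $f$ is as in Lemma~\ref{lem:flat} with $h_j=0$ and $h_i=a_i\cdot g$ for $i\ne j$. Take the gradient at $\mu=0$. Since $\nabla\lambda_j(0)=\lambda_j(x^*-\bar x)$, the claim follows from \eqref{eq:cum} and Lemma~\ref{lem:flat} with $m=s=1$.

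For (c), isoperimetry (F1) gives $\pi_j(\theta)\ge c\min\{p,1-p\}$, and so $\lambda_j\ge cp$. If $p<N^{-5}$, choose $\theta'<\theta$ with $\gamma_{K_j}(a\cdot x>\theta')=N^{-5}$. Apply (a) with $\theta'$ in place of $\theta$, and bound its left side by Lemma~\ref{lem:appell}. This gives $\pi_j(\theta')\le CN^{-5}\sqrt\ell$. The variance of $\pi_j$ is at most one, so by Chebyshev's inequality $\pi_j\ge1/8$ at some point to the left of $\theta'$. Log-concavity then implies $\pi_j(\theta)\le\pi_j(\theta')$. Hence $\lambda_j\le N^{-4}$.
\end{proof}

\subsection{One round of ascent}

\begin{lemma}\label{lem:round}
There are constants $r,c_1,A,\eta$ and $L_0\ge2$, depending only on $\sigma$ and $\beta$, such that the following holds for each fixed $b$. Suppose that $F_K(\mu)\ge N^{-b}$ and that $L=\log(1/p_j(\mu))$ lies in $[L_0,5\ell]$. Then, with probability at least $(\ell e^{L})^{-C}$, one round produces a point $\mu'$ with
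\[
\log(1/p_j(\mu'))\le(1-\eta^2)L,\qquad|\mu'-\mu|\le\eta\sqrt{2L}.
\]
\end{lemma}

\begin{proof}
Translate so that $\mu=0$. Put $p=e^{-L}$, $z=\nabla\log p_j(0)$ and $e=z/|z|$. By isoperimetry, $\pi_j(\theta)\ge cp\sqrt L$. Lemma~\ref{lem:score}(a) and Lemma~\ref{lem:appell} then give absolute constants $c_0,C_0$ with
\begin{equation}\label{eq:z}
c_0\sigma\sqrt L\le g\cdot z\le|z|\le C_0\sqrt L .
\end{equation}
Set $r=\lceil14/\beta\rceil$, $t=3(r+1)$ and $u=g^{\otimes r}\otimes e$. In this proof, $C_t$ denotes constants that depend on $t$ alone. By \eqref{eq:split},
\[
T:=\nabla^t\log F_K(0)=T_0+\Delta,\qquad T_0=\nabla^t\log F_{K_j}(0),\quad\Delta=\nabla^t\log(1-p_j)(0).
\]

\emph{The other facets.} Lemma~\ref{lem:flat}, applied to $K_j$ with $h_i=a_i\cdot g$ and $m=r$, gives
\begin{equation}\label{eq:T0}
\|T_0(u,\cdot,\cdot)\|\le C\ell^{t/2}N^{-7}\le N^{-6}.
\end{equation}

\emph{Facet $j$.} Lemma~\ref{lem:appell}, with $Q=K_j$, gives $\|\nabla^sp_j(0)\|\le C_tpL^{s/2}$ for $s\le t$. Differentiating the logarithm, we obtain
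\begin{equation}\label{eq:Delta}
\|\Delta\|\le C_tpL^{t/2},\qquad\Big\|\Delta+\frac{\nabla^tp_j(0)}{1-p}\Big\|\le C_tp^2L^{t/2}.
\end{equation}
For $s\ge2$, the tensor $\nabla^s\log p_j(0)$ is the difference of the cumulant tensors of $\gamma_{E_j}$ and $\gamma_{K_j}$. By (F1), its value on any $s$ unit vectors is bounded in terms of $s$. Expand the derivatives of $p_j=\exp(\log p_j)$ and use \eqref{eq:z}:
\[
\nabla^tp_j(0)(u,u,u)\ge p\big[(g\cdot z)^{3r}|z|^3-C_tL^{t/2-1}\big]\ge p\big[(c_0\sigma)^tL^{t/2}-C_tL^{t/2-1}\big].
\]
Choose $L_0$ so large, in terms of $t$ and $\sigma$, that this and \eqref{eq:Delta} imply
\begin{equation}\label{eq:signal}
-\Delta(u,u,u)\ge\tfrac12(c_0\sigma)^tpL^{t/2}.
\end{equation}

\emph{Extraction.} With probability at least $c/\ell$, the round draws $\hat L=\lceil L\rceil$ and $\|\hat T-T\|\le N^{-6}$. Recall that $p\ge N^{-5}$. By \eqref{eq:T0}--\eqref{eq:signal}, we can choose $c_1$ and $A\ge1$, in terms of $t$ and $\sigma$ only, such that $S=-\hat T$ and $\tau=c_1e^{-\hat L}\hat L^{t/2}$ satisfy
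\[
S(u,u,u)\ge\tau,\qquad\|S(u,\cdot,\cdot)\|\le A\tau .
\]
Lemma~\ref{lem:appell}, with $Q=\R^d$ and the event $K$, gives $\|T\|\le C\ell^{t/2}$. So $\|S\|\le D\tau$ with $D=\ell^te^{\hat L}$. By Lemma~\ref{lem:extract}, with probability at least $D^{-C}$ the vector $v$ satisfies $v\cdot e\ge\delta$, where $\delta$ depends only on $A$.

\emph{Progress.} At every point, the Hessian of $\log p_j$ is a difference of two covariance matrices, each between $0$ and $I$. It is therefore at least $-I$. Set $\eta=\delta c_0\sigma/2$; decreasing $\delta$ if necessary, we may assume that $\eta<1$. Since $L\le\hat L\le2L$,
\[
\log p_j(\eta\hat L^{1/2}v)-\log p\ \ge\ \eta\hat L^{1/2}\delta|z|-\tfrac12\eta^2\hat L\ \ge\ 2\eta^2L-\eta^2L .
\]
The constants $r,L_0,c_1,A,\eta$ were chosen without reference to $b$.
\end{proof}

\subsection{Recovery of a facet of constant weight}

\begin{lemma}\label{lem:locate}
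Fix $b$ and $L_0$. There are constants $\eta_1$ and $C_1$ such that the following holds. Suppose that $|\mu|\le R\sqrt\ell$, $F_K(\mu)\ge N^{-b}$ and $p_j(\mu)\ge e^{-L_0}$. Then the procedure of Section~\ref{sec:locate}, run with $N^C$ samples, returns with probability at least $N^{-C}$ a halfspace with $|\hat a-a|\le N^{-32}$ and $|\hat\theta-\theta|\le N^{-32}$.
\end{lemma}

\begin{proof}
Translate so that $\mu=0$, and use the notation of Lemma~\ref{lem:score}(b). By Lemma~\ref{lem:score}(c), $\lambda:=\lambda_j\ge c$.

\emph{Step 1: the covariance.} Let $\chi_1,\dots,\chi_d\le1$ be the eigenvalues of $\Sigma$. The relative entropy of $\gamma_K$ with respect to $\gamma$ is $\log(1/\gamma(K))$, and it is at least that of $N(\bar x,\Sigma)$. Thus
\begin{equation}\label{eq:KL}
|\bar x|^2+\sum_i(\chi_i-1-\log\chi_i)\le2\log(1/\gamma(K))\le2b\ell .
\end{equation}
It follows that $\chi_i\ge N^{-2b-1}$ for all $i$, and that at most $C\ell/\eta_1^2$ eigenvalues are below $1-\eta_1/2$. With probability at least $1/2$, the estimates $\hat x$ and $\hat\Sigma$ have error at most $N^{-2b-2}$. On this event, $\dim V\le C\ell/\eta_1^2$ and $\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_\op=o(1)$.

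Pass to the coordinates $y=\Sigma^{-1/2}(x-\hat x)$. In them, $\gamma_K$ is log-concave with covariance $I$ and mean of length $o(1)$, so (F3) applies to its marginals. Put
\[
\varsigma=(a^T\Sigma a)^{1/2},\qquad e_1=\Sigma^{1/2}a/\varsigma,\qquad h=(\theta-a\cdot\hat x)/\varsigma .
\]
Facet $j$ lies in the hyperplane $e_1\cdot y=h$, and the density of $e_1\cdot y$ at its endpoint $h$ is $\lambda\varsigma$. By (F3), $h\ge1/3$ and $\lambda\varsigma\le Ce^{-ch}$.

\emph{Step 2: the facet is large in these coordinates.} We claim that
\begin{equation}\label{eq:large}
\lambda\varsigma\ge c,\qquad h\le C .
\end{equation}
If $\varsigma\ge\sigma/4$, the first bound is clear, and it implies the second. Otherwise, take the inner product of the vector in Lemma~\ref{lem:score}(b) with $a$. Since $|a^T\Sigma g|\le\varsigma\le\alpha/4$, we get $\lambda\varsigma h\ge1/2$. Together with $\lambda\varsigma\le Ce^{-ch}$, this gives $h\le C$, and then $\lambda\varsigma\ge c$.

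Let $y^*=\Sigma^{-1/2}(x^*-\hat x)$ be the barycenter of the facet. For a unit vector $e_2\perp e_1$, let $f$ be the joint density of $(e_1\cdot y,e_2\cdot y)$. On the facet, $e_2\cdot y$ has the log-concave density $f(h,\cdot)/(\lambda\varsigma)$. By \eqref{eq:large} and (F3), this density is at most $Ce^{-c|\cdot|}$. As $e_2$ is arbitrary, $|y^*|\le C$. By (F3) again, there is a constant $\rho>0$ such that this density gives mass at least $1/4$ to $[e_2\cdot y^*+2\rho,\infty)$. Hence, for every $e_2$, there is a number $s_+$ with
\begin{equation}\label{eq:splus}
e_2\cdot y^*+2\rho\le s_+\le C,\qquad f(h,s_+)\ge c .
\end{equation}

\emph{Step 3: guessing the barycenter.} Lemma~\ref{lem:score}(b) and $\lambda\ge c$ give
\[
x^*-\hat x=\frac{(I-\hat\Sigma)g}{\alpha\lambda}+o(1).
\]
On $V^\perp$, the eigenvalues of $I-\hat\Sigma$ are at most $\eta_1$ in absolute value. So the vector $\hat\Sigma^{-1/2}(x^*-\hat x)$, whose length is at most $C$, lies within $C\eta_1+o(1)$ of $V$. Given a small constant $\rho_1$, choose $\eta_1$ small and $C_1$ large. With probability at least $(c\rho_1/C_1)^{\dim V}\ge N^{-C}$, the point $y^\circ=\Sigma^{-1/2}\hat\Sigma^{1/2}\hat y$ is then within $\rho_1$ of $y^*$.

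Let $y^\dagger$ be the positive multiple of $y^\circ$ with $e_1\cdot y^\dagger=h$. Since $e_1\cdot y^*=h\ge1/3$ and $|y^*|\le C$, we have $|y^\dagger-y^*|\le C\rho_1$. We choose $\rho_1$ so that this is at most $\rho$.

\emph{Step 4: the linear program.} Put $\epsilon_1=N^{-2b-70}$. By (F5), with $n\le N^C$ samples and with probability at least $1/2$, every halfspace that contains no sample has mass at most $\epsilon_1$. In the $y$-coordinates, the program \eqref{eq:lp} maximizes $w\cdot y^\dagger$. The vector $w^*=e_1/h$ is feasible and has value $1$.

Let $w$ be any feasible vector with $w\cdot y^\dagger\ge1$. Write $w=(1+\psi)w^*+\varphi e_2$, with $\varphi\ge0$ and a unit vector $e_2\perp e_1$. In the plane spanned by $e_1$ and $e_2$, let $y_+=(h,s_+)$ be the point given by \eqref{eq:splus}. Then
\begin{equation}\label{eq:margin}
\upsilon:=w\cdot y_+-1\ \ge\ (w\cdot y^\dagger-1)+\varphi\rho\ \ge\ 0 .
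\end{equation}
By (F3), $f\ge c$ on the disc of radius $1/10$ about the origin. By log-concavity, $f\ge c$ on the convex hull of this disc and $y_+$.

Suppose that $\upsilon>0$, and put $s=\upsilon/(2+2\upsilon)$. Consider the points $(1-s)y_++sy'$, where $y'$ ranges over the half of the disc on which $w\cdot y'\ge0$. They satisfy $w\cdot y\ge1+\upsilon/2$ and have total mass at least $cs^2$. Feasibility of $w$ forces $cs^2\le\epsilon_1$, so $\upsilon\le C\sqrt{\epsilon_1}$.

By \eqref{eq:margin}, both $\varphi$ and $w\cdot y^\dagger-1=\psi+\varphi\,e_2\cdot y^\dagger$ lie in $[0,C\sqrt{\epsilon_1}]$. Thus $|w-w^*|\le C\sqrt{\epsilon_1}$. In particular, the program has a maximizer, and every maximizer satisfies this bound.

In the original coordinates, $w^*$ becomes $a/(\varsigma h)$, which has length at least $c$. The error is at most $C\|\Sigma^{-1/2}\|_\op\sqrt{\epsilon_1}\le N^{-34}$. Finally, $|\hat x|\le C\sqrt\ell$, whether or not we undo the translation. Normalizing $w$ gives the stated accuracy for $\hat a$ and $\hat\theta$.
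\end{proof}

\subsection{Proof of Theorem~\ref{thm}}

Take $r,c_1,A,\eta,L_0$ from Lemma~\ref{lem:round}, and put $R=7/\eta$ and $b=1+2R+R^2/2$. By Appendix~\ref{app:impl}, $F_K(\mu)\ge N^{-b}$ whenever $|\mu|\le R\sqrt\ell$, and we may treat the samples from $\gamma_{K,\mu}$ as exact. Call $j$ \emph{relevant} if $p_j(0)\ge N^{-5}$.

\emph{Every relevant facet becomes a candidate.} Fix a relevant $j$. Consider a run of rounds in which the conclusion of Lemma~\ref{lem:round} holds each time, continued until $L<L_0$. The value of $L$ after $i$ rounds is at most $5\ell(1-\eta^2)^i$. So the run has at most $\lceil\eta^{-2}\log(5\ell)\rceil$ rounds, and the total distance moved is at most
\[
\eta\sqrt{10\ell}\,\sum_{i\ge0}(1-\eta^2)^{i/2}\le R\sqrt\ell .
\]
The trial is therefore not abandoned, and the lemma applies at each round. The probability of such a run is at least
\[
\prod_i\exp\big(-C\log\ell-5C\ell(1-\eta^2)^i\big)\ \ge\ \exp\big(-C'(\log\ell)^2-C'\ell\big)\ \ge\ N^{-C''}.
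\]
The number of rounds is drawn independently, and it equals the length of the run with probability at least $c/\log\ell$. Combining this with Lemma~\ref{lem:locate}, we find that one trial returns an $N^{-32}$-approximation of $(a_j,\theta_j)$ with probability at least $N^{-C}$. After $N^{C+1}$ trials, all relevant facets have such an approximation, except with probability $Ne^{-N}$.

We now assume that $\hat\nu$ has the accuracy required in Section~\ref{sec:screen}. By (F5), this fails with probability at most $1/(3N)$. We also use the following elementary fact: if the unit normals and the offsets of two halfspaces differ by at most $\epsilon$, then their symmetric difference has Gaussian measure at most $C\epsilon$.

\emph{These candidates are kept.} Let $j$ be relevant. Under $\gamma_K$, the density of $a_j\cdot x$ is log-concave and at most $N$. It equals $\lambda_j\ge cN^{-5}$ at $\theta_j$, by Lemma~\ref{lem:score}(c). By Chebyshev's inequality, it is at least $1/8$ at some point below $\theta_j-\zeta$. Hence
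\[
\gamma_K(a_j\cdot x>\theta_j-\zeta)\ge c\zeta N^{-5},\qquad\gamma_K(a_j\cdot x>\theta_j)=0 .
\]
Passing to an $N^{-32}$-approximation changes these masses by at most $CN^{-31}\le\zeta^2$. So the approximation satisfies \eqref{eq:test}.

\emph{Every kept candidate is close to a true constraint.} Suppose that $(\hat a,\hat\theta)$ satisfies \eqref{eq:test}. Then $\gamma_K(\hat a\cdot x>\hat\theta)\le3\zeta^2$, and the set
\[
H=K\cap\{\hat\theta-\zeta<\hat a\cdot x\le\hat\theta\}
\]
has $\gamma_K(H)\ge\zeta N^{-6}/2$. In particular $|\hat\theta|\le C\sqrt\ell$, so translation by $\zeta\hat a$ changes $\phi$ on $H$ by a factor of at most two. The points of $H$ that stay in $K$ under this translation therefore have $\gamma_K$-mass at most $6\zeta^2$.

Every other point of $H$ satisfies $\theta_i-\zeta<a_i\cdot x\le\theta_i$ for some $i$ with $a_i\cdot\hat a>0$. Since $k\le N$ and $\gamma(K)\ge1/N$, there is one such $i$ for which this slab meets $H$ in Gaussian measure at least $\zeta N^{-8}/4$. Two slabs of width $\zeta$ at angle $\omega$ meet in measure at most $\zeta^2/(2\pi\sin\omega)$. Hence $\sin\omega\le N^{-7}$ and $|\hat a-a_i|\le2N^{-7}$. As $\gamma(|x|>N)\le e^{-N}$, the two slabs share a point with $|x|\le N$. This gives $|\hat\theta-\theta_i|\le2\zeta+2N^{-6}\le N^{-5}$.

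Distinct true normals are at distance at least $(a_j-a_i)\cdot g_j\ge3\sigma/4$. So the final family contains exactly one candidate for each index that is approximated by a kept candidate. This proves (a).

\emph{The omitted facets do not matter.} Let $K^J$ be the polytope defined by the true constraints in $J$, and let $q=\gamma(K)/\gamma(K^J)$. Within $K^J$, the $\epsilon$-neighborhood of $K$ lies in the polytope obtained by raising the offsets outside $J$ by $\epsilon$. So the boundary measure of $K$ under $\gamma_{K^J}$ is at most $q\sum_{i\notin J}\lambda_i$. By Lemma~\ref{lem:score}(c), this is at most $qN^{-3}$.

Isoperimetry now gives $c\min\{q,1-q\}\le qN^{-3}$, whence $1-q\le CN^{-3}q$. That is, $\gamma(K^J\setminus K)\le CN^{-3}\gamma(K)$. By (a), $\gamma(\hat K\triangle K^J)\le CkN^{-5}\le CN^{-3}\gamma(K)$. Adding the two bounds proves (b).

There are $N^{O(1)}$ trials. Each handles tensors with $d^t$ entries and $N^{O(1)}$ samples, so the total cost is $N^{O(1)}$. \qed

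\subsection{Proof of Corollary~\ref{cor:smooth}}

Put $N=d^{B+1}$ and $g_j=\xi_j/|\xi_j|$. The vector $g_j$ is uniform on the sphere and independent of $a_i$ for $i\ne j$. Except with probability $Ck^2e^{-cd^{1/3}}$, we have for all $i\ne j$
\[
\varrho/2\le|\xi_j|\le2\varrho,\qquad|\bar a_j\cdot g_j|\le d^{-1/3},\qquad|a_i\cdot g_j|\le d^{-1/3}.
\]
Then $(\bar a_j+\xi_j)\cdot g_j\ge\varrho/4$ and $|\bar a_j+\xi_j|\le3$. So Assumption~\ref{ass} holds with $\sigma=\varrho/12$ and $\beta=1/(3B+3)$, for all choices of offsets at once. If $\gamma(K)\ge d^{-B}$, Theorem~\ref{thm} applies directly.

Given labeled examples, first estimate $\gamma(K)$ to within $\varepsilon/4$. If the estimate is at most $3\varepsilon/4$, return the empty set. Otherwise $\gamma(K)\ge\varepsilon/2\ge1/N$. Positive examples can then be obtained at polynomial cost by discarding the negative ones, and Theorem~\ref{thm} applies. \qed

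\subsection{Proof of Corollary~\ref{cor:inc}}

With $N=d^{B+1}$ and $g_j=a_j$, Assumption~\ref{ass} holds for $\sigma=1$ and $\beta=\kappa/(B+1)$. The rest of the preceding proof is unchanged. \qed

\section{Discussion}\label{sec:discussion}

The quasi-polynomial algorithms for polytopes approximate the indicator function by a polynomial whose degree grows with $k$. Under Assumption~\ref{ass}, cumulants of bounded order are enough to find the facets themselves. The cumulant tensor is useful although most of it is never explained: by Lemma~\ref{lem:flat}, each contraction with a private direction shrinks the contribution of all other facets by a power of $N$.

The exponent in Theorem~\ref{thm} is large, and we make no claim that the method is practical. The constant $A$ grows like $\sigma^{-t}$, with $t$ of order $1/\beta$, and a power of $A$ enters the exponent through Lemma~\ref{lem:extract}. A running time polynomial in $1/\varrho$ would need a different way of separating a facet from its neighbors. Assumption~\ref{ass} also excludes parallel facets, and hence centrally symmetric polytopes.

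Our arguments use the Gaussian law in two ways. Its restrictions to convex sets have sub-Gaussian concentration, and a polytope of mass $1/N$ has only $O(\log N)$ directions of reduced variance. It would be interesting to find substitutes for these properties under the uniform distribution on a polytope, which is the setting of \citet{FJK96}.

\appendix
\section{Implementation}\label{app:impl}

Let $|\mu|\le R\sqrt\ell$. By \eqref{eq:KL}, the mean of $\gamma_K$ has length at most $\sqrt{2\ell}$. Jensen's inequality gives $\E_{\gamma_K}e^{\mu\cdot x}\ge N^{-2R}$, and therefore
\[
F_K(\mu)=e^{-|\mu|^2/2}\,\gamma(K)\,\E_{\gamma_K}e^{\mu\cdot x}\ge N^{-1-2R-R^2/2}.
\]

To sample from $\gamma_{K,\mu}$, draw $x\sim\gamma_K$ and accept it with probability $\min\{1,N^{-M}e^{\mu\cdot x}\}$, where $M$ is a constant. We have
\[
\E_{\gamma_K}\big[e^{\mu\cdot x}\,\mathbf 1\{e^{\mu\cdot x}>N^M\}\big]\le N^{-M}\,\E_{\gamma_K}e^{2\mu\cdot x}\le N^{1+2R^2-M}.
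\]
So for large $M$, an accepted point is within total variation distance $N^{1+2R+2R^2-M}$ of $\gamma_{K,\mu}$, and the acceptance probability is at least $N^{-M-2R}/2$.

The number of tilted samples used by the algorithm is $N^{O(1)}$ and does not depend on $M$. We choose $M$ so that all of them can be coupled with exact samples, and obtained within $N^{O(1)}$ draws, except with probability $1/(3N)$.

By (F1) and \eqref{eq:KL}, each moment of bounded order of $\gamma_{K,\mu}$ is bounded by a power of $\ell$. There are $N^{O(1)}$ such moments, and cumulants are fixed polynomials in them. By Chebyshev's inequality, $N^{O(1)}$ samples estimate the mean, the covariance and the cumulant tensor of order $t$ to any prescribed accuracy $N^{-O(1)}$, with probability at least $1/2$.

\section{Concentration results}\label{app:conc}

We use the following published facts. The constants $c$ and $C$ in this list are absolute.

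\begin{enumerate}
\item[(F1)] For convex $Q$, the law $\gamma_Q$ is the image of $\gamma$ under a $1$-Lipschitz map \citep{C00}. It therefore inherits three Gaussian inequalities.
\begin{itemize}
\item Its covariance is at most $I$, and centered unit linear forms are sub-Gaussian. Their joint cumulants of order $s\ge2$ are thus bounded in terms of $s$.
\item If a set has measure $q$ or $1-q$, with $q\le1/2$, then its boundary measure is at least $cq\sqrt{\log(1/q)}$.
\item For a polynomial $f$ with values in a Euclidean space and $q\ge2$, the $L^q$ norm of $|f-\E f|$ is at most $C\sqrt q$ times the $L^q$ norm of $\|\nabla f\|$ \citep{P86}.
\end{itemize}
\item[(F2)] Marginals of log-concave functions are log-concave \citep{P73}.
\item[(F3)] A log-concave density $f$ on $\R$ or $\R^2$ with mean zero and identity covariance satisfies $f(y)\le Ce^{-c|y|}$ everywhere and $f(y)\ge c$ for $|y|\le1/9$. On $\R$, also $f\le1$. Every log-concave law on $\R$ gives mass at least $1/e$ to each side of its mean \citep[Section~5]{LV07}.
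\item[(F4)] For symmetric matrices $B_i$, independent standard Gaussians $\xi_i$ and an integer $q\ge1$, we have $\E\tr(\sum_i\xi_iB_i)^{2q}\le(2q)^q\tr(\sum_iB_i^2)^q$ \citep{B01}.
\item[(F5)] For any law on $\R^d$, a sample of size polynomial in $d$, $1/\epsilon$ and $\log(1/\delta)$ gives the masses of all halfspaces to within $\epsilon$, with probability at least $1-\delta$ \citep{VC71}.
\end{enumerate}

The first lemma extends the Gaussian level-$s$ inequality to restricted Gaussians. It iterates the moment inequality in (F1), in the manner of \citet{AW15}.

\begin{lemma}\label{lem:appell}
Let $Q$ be convex with positive measure, let $E$ be measurable, and put $p(\mu)=\gamma_{Q,\mu}(E)$ and $p=p(0)>0$. For every $s\ge0$,
\[
\|\nabla^sp(0)\|\le C_s\,p\,(\log(e/p))^{s/2},
\]
where $C_s$ depends only on $s$.
\end{lemma}

\begin{proof}
Expectations are with respect to $\gamma_Q$. Let $H_s(x)$ be the tensor $\nabla_\mu^s\big(e^{\mu\cdot x}/\E e^{\mu\cdot x}\big)$ at $\mu=0$. Then $\nabla^sp(0)=\E[\mathbf 1_EH_s]$, and $\E H_s=0$ for $s\ge1$.

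Let $U$ be a symmetric $s$-linear form with values in a Euclidean space, and put $f_U=U(H_s)$. Differentiating the generating function in $x$ shows that $\nabla f_U=s\,U(H_{s-1},\cdot)$. This is $s$ times a function of the same type, with order $s-1$, a larger target space and the same $\|U\|$. By (F1) and induction on $s$, the $L^q$ norm of $|f_U|$ is at most $s!\,(C\sqrt q)^s\|U\|$.

For real-valued $U$, H\"older's inequality now gives
\[
|U(\nabla^sp(0))|\le p^{1-1/q}\,s!\,(C\sqrt q)^s\|U\| .
\]
Take $q=2\log(e/p)$ and maximize over $\|U\|=1$.
\end{proof}

The second lemma analyzes the procedure of Section~\ref{sec:extract}. It assumes no decomposition of the tensor. Its success probability depends on the Frobenius norm and not on the dimension, which is what allows us to multiply the probabilities of a growing number of rounds.

\begin{lemma}\label{lem:extract}
Let $S$ be a symmetric tensor of order three on $\R^{d^r}\otimes\R^d$, and let $u=u_0\otimes e$ with unit vectors $u_0$ and $e$. Suppose that $\tau>0$, $A\ge1$, $D\ge3$ and
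\[
S(u,u,u)\ge\tau,\qquad\|S(u,\cdot,\cdot)\|\le A\tau,\qquad\|S\|\le D\tau .
\]
Then the procedure returns a vector $v$ with $v\cdot e\ge\delta$, with probability at least $D^{-C}$. The constants $\delta>0$ and $C$ depend only on $A$.
\end{lemma}

\begin{proof}
Let $M=8A^2$, $u'=u-Pu$ and $S'=S(P\cdot,P\cdot,P\cdot)$. Since $|S_{(1)}^Tu|\le A\tau$, the definition of $P$ gives $|u'|\le A/M$ and $\|S(Pu,\cdot,\cdot)\|\le A\tau$. In the identity
\[
S(u,u,u)-S'(u,u,u)=S(u',u,u)+S(Pu,u',u)+S(Pu,Pu,u'),
\]
each term on the right is at most $A^2\tau/M=\tau/8$ in absolute value. So $B_0=S'(u,\cdot,\cdot)$ satisfies
\[
u^TB_0u\ge\tau/2,\qquad\|B_0\|\le A\tau .
\]

Write $W=\xi u+W'$ with $W'\perp u$. Then $B=\xi B_0+B'$, where $B'=S'(W',\cdot,\cdot)$ is independent of $\xi$. The matrix variance of $B'$ is dominated by $S'_{(1)}S'^T_{(1)}$, which has operator norm at most $(M\tau)^2$ and trace at most $(D\tau)^2$. By (F4) with $q=\lceil\log D\rceil$ and Markov's inequality, $\|B'\|_\op\le6\sqrt{2q}\,M\tau$ with probability at least $3/4$. Independently, $\xi\ge96\sqrt{2q}\,M$ with probability at least $D^{-C}$. On both events, $\bar B=B/\xi$ satisfies $\|\bar B-B_0\|_\op\le\tau/16$.

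Outside the top $n_1$, the eigenvalues of $\bar B$ have absolute value at most $A\tau/\sqrt{n_1}+\tau/16\le\tau/4$. Let $\Pi$ project onto the top $n_1$ eigenvectors. Since $\|\bar B\|_\op\le2A\tau$,
\[
7\tau/16\le u^T\bar Bu\le2A\tau\,|\Pi u|^2+\tau/4 .
\]
Hence one of these eigenvectors $w$ has $(w\cdot u)^2\ge\delta_1^2:=1/(11An_1)$.

As a $d^r\times d$ matrix, $w$ has Frobenius norm one and $|we|\ge\delta_1$. Outside the top $n_2$, its squared singular values are at most $1/n_2\le\delta_1^2/4$. So one of the top $n_2$ right singular vectors satisfies $(v\cdot e)^2\ge3\delta_1^2/(4n_2)=:\delta^2$. The procedure picks this $w$, this $v$ and the correct sign with probability at least $1/(2n_1n_2)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Adamczak and Wolff(2015)]{AW15} Adamczak, R. and Wolff, P. (2015). Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. \emph{Probab. Theory Related Fields} 162.

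\bibitem[Alman et al.(2026)]{APS26} Alman, J., Patel, S. and Servedio, R. A. (2026). Learning functions of halfspaces. arXiv:2603.08700.

\bibitem[Anderson et al.(2013)]{AGR13} Anderson, J., Goyal, N. and Rademacher, L. (2013). Efficient learning of simplices. \emph{COLT}.

\bibitem[Anderson et al.(1998)]{AHT98} Anderson, N. H., Hall, P. and Titterington, D. M. (1998). Edgeworth expansions in very-high-dimensional problems. \emph{J. Statist. Plann. Inference} 70.

\bibitem[Awasthi et al.(2021)]{ATV21} Awasthi, P., Tang, A. and Vijayaraghavan, A. (2021). Efficient algorithms for learning depth-2 neural networks with general ReLU activations. \emph{NeurIPS}.

\bibitem[Blum and Kannan(1997)]{BK97} Blum, A. and Kannan, R. (1997). Learning an intersection of a constant number of halfspaces over a uniform distribution. \emph{J. Comput. System Sci.} 54.

\bibitem[Buchholz(2001)]{B01} Buchholz, A. (2001). Operator Khintchine inequality in non-commutative probability. \emph{Math. Ann.} 319.

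\bibitem[Caffarelli(2000)]{C00} Caffarelli, L. A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214.

\bibitem[Chandrasekaran et al.(2024)]{CKKMS24} Chandrasekaran, G., Klivans, A., Kontonis, V., Meka, R. and Stavropoulos, K. (2024). Smoothed analysis for learning concepts with low intrinsic dimension. \emph{COLT}.

\bibitem[Daniely et al.(2023)]{DSV23} Daniely, A., Srebro, N. and Vardi, G. (2023). Computational complexity of learning neural networks: smoothness and degeneracy. \emph{NeurIPS}.

\bibitem[Diakonikolas et al.(2026)]{DIKM26} Diakonikolas, I., Iakovidis, G., Kane, D. M. and Ma, M. (2026). Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264.

\bibitem[Diakonikolas et al.(2018)]{DKS18} Diakonikolas, I., Kane, D. M. and Stewart, A. (2018). Learning geometric concepts with nasty noise. \emph{STOC}.

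\bibitem[Fang and Koike(2021)]{FK21} Fang, X. and Koike, Y. (2021). High-dimensional central limit theorems by Stein's method. \emph{Ann. Appl. Probab.} 31.

\bibitem[Frieze et al.(1996)]{FJK96} Frieze, A., Jerrum, M. and Kannan, R. (1996). Learning linear transformations. \emph{FOCS}.

\bibitem[Goyal et al.(2014)]{GVX14} Goyal, N., Vempala, S. and Xiao, Y. (2014). Fourier PCA and robust tensor decomposition. \emph{STOC}.

\bibitem[Hsu et al.(2022)]{HSSV22} Hsu, D., Sanford, C., Servedio, R. A. and Vlatakis-Gkaragkounis, E.-V. (2022). Near-optimal statistical query lower bounds for agnostically learning intersections of halfspaces with Gaussian marginals. \emph{COLT}.

\bibitem[Hyv\"arinen(2005)]{H05} Hyv\"arinen, A. (2005). Estimation of non-normalized statistical models by score matching. \emph{J. Mach. Learn. Res.} 6.

\bibitem[Kalai et al.(2009)]{KST09} Kalai, A. T., Samorodnitsky, A. and Teng, S.-H. (2009). Learning and smoothed analysis. \emph{FOCS}.

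\bibitem[Klivans et al.(2008)]{KOS08} Klivans, A., O'Donnell, R. and Servedio, R. A. (2008). Learning geometric concepts via Gaussian surface area. \emph{FOCS}.

\bibitem[Klivans and Sherstov(2009)]{KS09} Klivans, A. and Sherstov, A. (2009). Cryptographic hardness for learning intersections of halfspaces. \emph{J. Comput. System Sci.} 75.

\bibitem[Kontonis et al.(2019)]{KTZ19} Kontonis, V., Tzamos, C. and Zampetakis, M. (2019). Efficient truncated statistics with unknown truncation. \emph{FOCS}.

\bibitem[Lov\'asz and Vempala(2007)]{LV07} Lov\'asz, L. and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30.

\bibitem[Ma et al.(2016)]{MSS16} Ma, T., Shi, J. and Steurer, D. (2016). Polynomial-time tensor decompositions with sum-of-squares. \emph{FOCS}.

\bibitem[Nazarov(2003)]{N03} Nazarov, F. (2003). On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807.

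\bibitem[Patel and Vempala(2026)]{PV26} Patel, S. and Vempala, S. (2026). Tight bounds for learning polyhedra with a margin. arXiv:2604.14614.

\bibitem[Pesenti et al.(2026)]{PSW26} Pesenti, L., Slot, L. and Wiedmer, M. (2026). Agnostic learning in (almost) optimal time via Gaussian surface area. arXiv:2603.06027.

\bibitem[Pisier(1986)]{P86} Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. \emph{Probability and Analysis}, Lecture Notes in Math. 1206.

\bibitem[Pr\'ekopa(1973)]{P73} Pr\'ekopa, A. (1973). On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34.

\bibitem[Schramm and Steurer(2017)]{SS17} Schramm, T. and Steurer, D. (2017). Fast and robust tensor decomposition with applications to dictionary learning. \emph{COLT}.

\bibitem[Tikhonov and Vasilyan(2026)]{TV26} Tikhonov, S. and Vasilyan, A. (2026). Proper agnostic learning of functions of halfspaces under Gaussian marginals. arXiv:2605.27594.

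\bibitem[Vapnik and Chervonenkis(1971)]{VC71} Vapnik, V. N. and Chervonenkis, A. Ya. (1971). On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory Probab. Appl.} 16.

\bibitem[Vempala(2010)]{V10} Vempala, S. (2010). Learning convex concepts from Gaussian distributions with PCA. \emph{FOCS}.

\end{thebibliography}
\end{document}
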